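\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ddc}{dd^c}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fc}{\mathscr F}
\newcommand{\Hc}{\mathscr H}
\newcommand{\Nc}{\mathscr N}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}

\title[Lelong numbers and the holonomy cocycle]{The generalized Lelong numbers and the holonomy cocycle of singular foliations in any dimension}
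\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact complex manifold of dimension $k\geq2$, and let $\Fc$ be a holomorphic foliation by curves on $X$ which directs no nonzero positive closed current. Assume that the singularities are non-degenerate and that no two eigenvalues of a singularity have a positive ratio. Let $T$ be a positive harmonic current directed by $\Fc$. We obtain three results.

Firstly, the functional which defines the generalized Lelong number of $T\otimes T$ along the diagonal decays like a power of $|\log r|$ at radius $r$.

Secondly, the holonomy cocycle is integrable with respect to the harmonic measure of $T$. This solves in every dimension, for such foliations, the integrability problem which V.-A.~Nguy\^en solved on projective surfaces.

Finally, the Lyapunov exponents exist, their sum is given by a cohomological formula, and the smallest one is negative. For a dense open set of foliations of degree $d\geq2$ on $\P^k$, the sum is $-(d+k)/(d-1)$.

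The manifold need not be K\"ahler and the singularities need not be linearizable.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $X$ be a compact complex manifold of dimension $k\geq2$ with a Hermitian form $\omega$. We normalize $d^c$ so that $\ddc=\frac i\pi\partial\overline\partial$. A holomorphic foliation by curves $\Fc$ with finite singular set $E$ is given by a line bundle $T_\Fc$ and a morphism $T_\Fc\to TX$ vanishing exactly on $E$. Locally it is generated by a holomorphic vector field $v$. Let $K_\Fc$ be the dual of $T_\Fc$, and let $N:=TX/T_\Fc$ be the normal bundle on $X\setminus E$. Its determinant extends to $X$ as $\Nc:=K_X^{-1}\otimes K_\Fc$.

\begin{definition}\rm
Let $a\in E$ and let $\lambda_1,\ldots,\lambda_k$ be the eigenvalues of $Dv(a)$. The point $a$ is {\it non-degenerate} if no $\lambda_j$ vanishes. A non-degenerate point is {\it non-nodal} if $\lambda_i/\lambda_j\notin(0,\infty)$ for all $i\neq j$, and {\it hyperbolic} if $\lambda_i/\lambda_j\notin\R$ for all $i\ne j$.
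\end{definition}

\begin{definition}\rm
A positive current $T$ of bidimension $(1,1)$ on $X$ is {\it directed} if $T\wedge\phi=0$ for every local holomorphic $1$-form $\phi$ on $X\setminus E$ which vanishes on the leaves. It is {\it harmonic} if $\ddc T=0$ on $X$. Its mass is $\langle T,\omega\rangle$.
\end{definition}

Nonzero directed positive harmonic currents always exist, by Berndtsson--Sibony \cite{BS}. In a flow box $\D\times\Sigma$ with coordinates $(\zeta,\alpha)$, where $\Sigma\subset\C^{k-1}$, such a current has the form
\begin{equation}\label{e:decomposition}
T=\int_\Sigma h_\alpha\,[\D\times\{\alpha\}]\,dm(\alpha).
\end{equation}
Here $m$ is a Radon measure, called the {\it transverse measure}, and $h_\alpha$ is a positive harmonic function with $h_\alpha(0)=1$. These data are essentially unique, see \cite{DNS12}.

\subsection{Main purpose of this work}

Suppose that the leaves are hyperbolic Riemann surfaces, and let $g_P$ be the area form of their Poincar\'e metric, of curvature $-1$. The measure $\mu:=T\wedge g_P$ is the {\it harmonic measure} of $T$. The transverse dynamics of $\Fc$ is described by the {\it holonomy cocycle}, that is, by the derivative of the holonomy along leafwise Brownian paths. In unit time, the logarithm of this derivative may be as large as $|\log\dist(x,E)|$, where $x$ is the starting point. To apply Oseledec's theorem one therefore wants
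\begin{equation}\label{e:integrability}
\int|\log\dist(x,E)|\,d\mu(x)<\infty.
\end{equation}
The finiteness of the Lelong numbers of $T$ only gives $\mu\{|\log\dist(\cdot,E)|>t\}=O(1/t)$, which just fails to imply \eqref{e:integrability}. The following questions come from Nguy\^en's work \cite{Ng17,Ng18b}, see also his survey \cite{Ng21}.

\smallskip
\noindent{\bf Problem 1.} {\it Is the holonomy cocycle integrable in dimension $k\geq3$, in particular for a generic foliation of degree $d\geq2$ on $\P^k$?}

\smallskip
\noindent{\bf Problem 2.} {\it If so, do the cohomological formula and the negativity of the Lyapunov exponent, which are known on projective surfaces, have counterparts in higher dimension?}

\smallskip
We answer both questions positively for all foliations with non-nodal singularities which direct no nonzero positive closed current. This class contains a dense open set of foliations of each degree $d\geq2$ on $\P^k$.

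\smallskip
{\bf Notation.} We write $\D$ and $\B$ for the unit balls of $\C$ and $\C^{k-1}$, and $\B(\alpha,r)$ for the ball of center $\alpha$ and radius $r$ in $\C^{k-1}$. The symbols $\lesssim$ and $\approx$ denote inequalities up to multiplicative constants.

\subsection{Known results}

In coordinates $z$ centered at $a\in E$, set
$$\nu(T,a,r):=\frac1{r^2}\int_{\|z\|<r}T\wedge\ddc\|z\|^2.$$
By Skoda \cite{Sk} this function is increasing in $r$. Up to normalization, its limit at $0$ is the Lelong number. Nguy\^en proved that the limit vanishes at a linearizable hyperbolic singularity when $T$ gives no mass to the invariant coordinate hyperplanes, first for $k=2$ \cite{Ng18a} and then for all $k$ \cite{NgIII}. These are local theorems and they give no rate, whereas \eqref{e:integrability} requires one. On surfaces he obtained the following global result.

\begin{theorem}\label{T:Nguyen}{\rm (Nguy\^en \cite{Ng18b,NgII})}
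Let $X$ be a projective surface and let $\Fc$ have only hyperbolic singularities.
\begin{enumerate}
\item If $\Fc$ is Brody hyperbolic, that is, $\omega\lesssim g_P$ on the leaves, and if $T$ gives no mass to invariant analytic curves, then \eqref{e:integrability} holds.
\item If $\Fc$ directs no nonzero positive closed current, then the Lyapunov exponent is negative and equals $-\langle T,c_1(\Nc)\rangle/\langle T,c_1(K_\Fc)\rangle$.
\end{enumerate}
\end{theorem}

For transversely conformal foliations without singularities, results of the second type go back to Candel \cite{Ca} and Deroin--Kleptsyn \cite{DK}. To our knowledge, \eqref{e:integrability} was not known for generic foliations on $\P^k$ for any $k\geq3$.

\subsection{The generalized Lelong numbers along the diagonal}

Our method is related to an idea of Nguy\^en \cite{Ng25}. The tangent classes of Dinh--Sibony \cite{DS} are limits of explicit integrals over tubes, the generalized Lelong functionals. For a tensor product along the diagonal, the size of these functionals at positive radius, measured with a logarithmic weight, carries information which is lost in the limit. In \cite{Ng25} this is used to intersect positive closed currents.

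We consider such a functional for the non-closed current $T\otimes T$. Let $B=\D'\times\Sigma'$ be relatively compact in a flow box. For the flat metrics and the admissible map $(x,y)\mapsto(x,y-x)$, the functional of index $1$ in \cite[Section 2]{Ng25} is
$$\nu_1(T\otimes T,B,r):=\frac1{r^2}\int_{x\in B,\ \|y-x\|<r}(T\otimes T)\wedge\ddc\|x\|^2\wedge\ddc\|y-x\|^2.$$
For small $r$, \eqref{e:decomposition} and the mean value property give
\begin{equation}\label{e:functional}
\nu_1(T\otimes T,B,r)=2\int_{\Sigma'\times\Sigma}\Big(1-\frac{\|\alpha-\beta\|^2}{r^2}\Big)^+\Big(\int_{\D'}h_\alpha h_\beta\,\ddc|\zeta|^2\Big)dm(\alpha)\,dm(\beta).
\end{equation}
We replace the kernel in \eqref{e:functional} by one which is spread logarithmically over the radii $e^{-2R}\leq r\leq e^{-R}$. The density of the resulting functional with respect to $T$ is harmonic on plaques, and it depends on the flow box only up to $O(1/R)$. This forces its product with $T$ to be almost closed. If $\Fc$ directs no closed current, the product must be small. Hence $T$ has little mass near the separatrices. A leafwise superharmonic barrier then carries this information into the singular points.

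Several other ideas are borrowed. The self-intersection of a harmonic current was exploited on surfaces by Forn\ae ss--Sibony \cite{FS} and Dinh--Nguy\^en--Sibony \cite{DNS22}. Lemma \ref{L:Caccioppoli} is a quantitative form of Garnett's argument \cite{Ga} that bounded leafwise harmonic functions are constant on almost every leaf. Lemma \ref{L:Sullivan} is Sullivan's duality \cite{Su}. For random homeomorphisms of a compact manifold, Gorodetski--Kleptsyn--Monakov \cite{GKM} and Monakov \cite{Mo} used an energy of pairs to show that the absence of an invariant measure makes stationary measures regular. Theorem \ref{T:1} is a result of the same kind.

\subsection{Organization of the article}

Section \ref{S:Results} states the three main results. Section \ref{S:Background} sets up uniform flow boxes and integration by parts on $X\setminus E$. Section \ref{S:Diagonal} proves the first main result. Sections \ref{S:Barrier} and \ref{S:Holonomy} prove the second one, which answers Problem 1. Section \ref{S:Lyapunov} proves the third one, which answers Problem 2.

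\section{Statement of main results}\label{S:Results}

\noindent{\bf Standing Hypothesis.} {\it All singularities of $\Fc$ are non-degenerate. The set $M\subset X$ is compact, $M\setminus E$ is a union of leaves, and $M$ supports no nonzero directed positive closed current. The current $T$ is a nonzero directed positive harmonic current supported in $M$.}

\smallskip
The main case is $M=X$. When $T$ has mass $1$, the constants in Theorems \ref{T:1} and \ref{T:2} do not depend on $T$.

\subsection{First main result: decay of the generalized Lelong functional}

\begin{theorem}\label{T:1}
Assume the Standing Hypothesis. For every flow box $\D\times\Sigma$ and every compact set $\Sigma'\subset\Sigma$, there is $c>0$ such that
$$(m\otimes m)\{(\alpha,\beta)\in\Sigma'\times\Sigma':\ \|\alpha-\beta\|<r\}\leq c|\log r|^{-1/4}\qquad\text{for } 0<r<1/2.$$
Consequently, $\nu_1(T\otimes T,B,r)=O(|\log r|^{-1/4})$, and $m(\B(\alpha,r))=O(|\log r|^{-1/8})$ locally uniformly in $\alpha$.
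\end{theorem}

\subsection{Second main result: integrability of the holonomy cocycle}

We will see in Lemma \ref{L:Poincare} that the leaves in $M$ are hyperbolic and that $\mu=T\wedge g_P$ is finite. Let $\Delta_P$ be the Poincar\'e Laplacian, so that $(\Delta_Pf)g_P=2\pi\,\ddc f$ on the leaves. Let $W_x$ be the law of the leafwise Brownian motion with generator $\Delta_P$ starting at $x$. Set $\bar\mu:=\int W_x\,d\mu(x)$. For a leafwise path $\gamma$, let
$$\Hc(\gamma,t):N_{\gamma(0)}\to N_{\gamma(t)}$$
be the derivative of the holonomy along $\gamma|_{[0,t]}$. Norms on $N$ are induced by $\omega$.

When all singularities are non-nodal, let $\varkappa\in[0,1)$ be the maximum of $0$ and of the numbers $\cos\arg(\lambda_i/\lambda_j)$, for $i\neq j$ and all points of $E$. Set
\begin{equation}\label{e:delta}
\delta:=(1-\varkappa^2)/12.
\end{equation}
If $E$ is empty, we agree that $\dist(\cdot,E)=1$.

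\begin{theorem}\label{T:2}
Assume the Standing Hypothesis and that all singularities are non-nodal. Then:
\begin{enumerate}
\item $\nu(T,a,r)=O(|\log r|^{-\delta})$ as $r\to0$, for every $a\in E$;
\item $\int|\log\dist(x,E)|^{1+\delta}\,d\mu(x)<\infty$;
\item the functions $\gamma\mapsto\sup_{0\leq t\leq1}\log^+\|\Hc(\gamma,t)^{\pm1}\|$ belong to $L^{1+\delta}(\bar\mu)$.
\end{enumerate}
\end{theorem}

\subsection{Third main result: the Lyapunov exponents}

The leafwise form $d\log h_\alpha$ does not depend on the flow box. When $\mu$ is a probability measure, consider the entropy (compare Kaimanovich \cite{Ka})
$$H(T):=\int|d\log h_\alpha|_P^2\,d\mu,$$
where $|\cdot|_P$ is the Poincar\'e norm. The {\it upper transverse dimension} of $T$ at $(\zeta,\alpha)$ is
$$\limsup_{r\to0}\frac{\log m(\B(\alpha,r))}{\log r}.$$
As for every Radon measure on $\R^{2k-2}$, it is at most $2k-2$ almost everywhere.

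\begin{theorem}\label{T:3}
Keep the hypotheses of Theorem \ref{T:2}. Suppose that $T$ is extremal in the cone of directed positive harmonic currents and that $\mu$ is a probability measure. Then:
\begin{enumerate}
\item There are real numbers $\chi_1\geq\cdots\geq\chi_{k-1}$ such that, for $\bar\mu$-almost every $\gamma$, the $j$-th singular value of $\Hc(\gamma,t)$ is $e^{t\chi_j+o(t)}$ as $t\to\infty$.
\item We have $\langle T,c_1(K_\Fc)\rangle=1/2\pi$ and
$$\chi_1+\cdots+\chi_{k-1}=-\frac{\langle T,c_1(\Nc)\rangle}{\langle T,c_1(K_\Fc)\rangle}.$$
\item The upper transverse dimension is $\mu$-almost everywhere equal to a constant $\bar d$, and
$$0<H(T)\leq-\bar d\,\chi_{k-1}.$$
In particular, $\chi_{k-1}<0$ and $\bar d>0$.
\end{enumerate}
\end{theorem}

Here $c_1$ denotes the Chern form of a smooth Hermitian metric. The pairings do not depend on the metric, since $\ddc T=0$.

Let $k,d\geq2$. By Lins Neto--Soares \cite{LS} and Brunella \cite{Br}, the space of foliations by curves of degree $d$ on $\P^k$ contains a dense open set whose members have only hyperbolic singularities and direct no nonzero positive closed current. Since $K_\Fc=\mathcal O(d-1)$ and $\Nc=\mathcal O(d+k)$, we obtain the following consequence.

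\begin{corollary}
For every foliation in this dense open set, the holonomy cocycle is integrable for every directed positive harmonic current. For every extremal one,
$$\chi_1+\cdots+\chi_{k-1}=-\frac{d+k}{d-1}\qquad\text{and}\qquad\chi_{k-1}\leq-\frac{d+k}{(k-1)(d-1)}.$$
\end{corollary}

\begin{remark}\rm
For $k=2$, Theorem \ref{T:3} extends Theorem \ref{T:Nguyen} (2) to non-projective surfaces and to singularities with a negative ratio of eigenvalues. On the other hand, Theorem \ref{T:Nguyen} (1) allows the support of $T$ to carry a closed current, and we do not treat that case. For $k\geq3$ we make no claim on the uniqueness of $T$ or on the sign of $\chi_1$.
\end{remark}

\section{Background}\label{S:Background}

The Standing Hypothesis is in force from now on. Until the end of Section \ref{S:Holonomy}, the current $T$ has mass $1$.

\subsection{The cylindrical metric}

Around the points of $E$ fix disjoint coordinate balls $\{\|z\|<1\}$ on which $\|v(z)\|\approx\|z\|$. Fix a smooth function $s:X\setminus E\to[1,\infty)$ which equals $-\log\|z\|$ on the balls $\{\|z\|<e^{-2}\}$ and is at most $2$ elsewhere. Set
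$$\hat\omega:=e^{2s}\omega\qquad\text{and}\qquad\sigma:=T\wedge\hat\omega.$$
The form $ds$ is bounded for $\hat\omega$. Near $E$, the restriction of $\hat\omega$ to the leaves is comparable to $i\,d\zeta\wedge d\bar\zeta$, where $\zeta$ is the complex time of $v$. We define leafwise operators by
$$\ddc f=(\Delta f)\,\hat\omega\qquad\text{and}\qquad df\wedge d^cf=|\nabla f|^2\,\hat\omega\qquad\text{on the leaves.}$$

Since $\ddc T=0$, the Lelong--Jensen formula (\cite{Sk}, see also \cite[Section 4]{Ng25}) reads
$$\nu(T,a,r_2)-\nu(T,a,r_1)=\int_{r_1\leq\|z\|<r_2}T\wedge\ddc\log\|z\|^2\geq0.$$
So $\nu(T,a,r)$ is bounded, $T$ has no mass on $E$, and
\begin{equation}\label{e:Skoda}
\sigma\{n\leq s\leq n+1\}\lesssim1\quad\text{for all } n,\qquad\int|\Delta s|\,d\sigma\lesssim1.
\end{equation}
Fix a smooth function $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $L\geq1$ set $\psi_L:=\psi(s/L)$. By \eqref{e:Skoda},
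\begin{equation}\label{e:cutoff}
\sigma(\supp\psi_L)\lesssim L\qquad\text{and}\qquad\int\big(|\nabla\psi_L|^2+|\Delta\psi_L|\big)d\sigma\lesssim\frac1L.
\end{equation}

\subsection{Uniform flow boxes}

\begin{lemma}\label{L:boxes}
There are $\varrho\in(0,1/10)$ and flow boxes $\Phi_x:\D\times\B\to U_x$, centered at the points $x\in X\setminus E$, with the following properties. We write $U_x(t):=\Phi_x(t\D\times t\B)$. All constants are independent of the points.
\begin{enumerate}
\item $\Phi_x^*\hat\omega$ is comparable to the Euclidean metric.
\item If $U_x(4\varrho)$ meets $U_y(4\varrho)$, then $U_x(4\varrho)\subset U_y(1/2)$. On $U_x(4\varrho)$ the change of coordinates has the form
$$(\zeta,\alpha)\mapsto(\xi(\zeta,\alpha),g(\alpha))$$
and has bounded first and second derivatives. Moreover, $\|g(\alpha)-g(\beta)\|\approx\|\alpha-\beta\|$, and $g(\B(\alpha,r))\supset\B(g(\alpha),cr)$ for $\|\alpha\|\leq3\varrho$ and $r\leq\varrho$.
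\item There are points $x_i$, with a bounded number of them in each set $\{n\leq s\leq n+1\}$, and a smooth partition of unity $(\rho_i)$ on $X\setminus E$ such that $\supp\rho_i\Subset V_i:=U_{x_i}(\varrho)$ and the functions $\rho_i\circ\Phi_{x_i}$ are bounded in $\mathcal C^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a compact subset of $X\setminus E$, assertion (1) is the flow box theorem. If $r=\|z(x)\|$ is small, apply the dilation $z\mapsto z/r$. On the shell $\{1/2<\|z\|<2\}$, the metric $\hat\omega$ becomes uniformly comparable to the Euclidean one, and $v$ becomes $v(rz)/r$. Together with the linear part of $v$, these vector fields form a compact family without zeros on the shell. So they have flow boxes of uniform size, and (1) follows.

By (1), the $\hat\omega$-diameter of $U_x(t)$ is $O(t)$, and $U_y(1/2)$ contains an $\hat\omega$-ball of fixed radius around $y$. Hence there is $t_0>0$ such that $U_x(t_0)\subset U_y(1/2)$ whenever $U_x(t_0)$ meets $U_y(t_0)$. On $U_x(t_0)$ the change of coordinates preserves the plaques, so it has the stated form. Its differential is bounded with bounded inverse, and the same then holds for $Dg$. Cauchy's estimates and the inverse function theorem give (2) for $\varrho\ll t_0$.

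For (3), take a maximal $\epsilon$-separated set for $\hat\omega$, with $\epsilon$ so small that the boxes $U_{x_i}(\varrho/2)$ cover $X\setminus E$. The sets $\{n\leq s\leq n+1\}$ have bounded $\hat\omega$-volume, which bounds the number of points. Transport a fixed bump function to each $V_i$ and divide by the sum.
\end{proof}

Let $(h,m)$ be the data \eqref{e:decomposition} in $U_x$. The function $s$ has bounded oscillation on $U_x$. So \eqref{e:Skoda}, the mean value property and Harnack's inequality give
\begin{equation}\label{e:Harnack}
m(\B)\approx\sigma(U_x)\lesssim1,\qquad h_\alpha\approx1\ \text{ and }\ |dh_\alpha|\lesssim1\ \text{ on }\tfrac12\D.
\end{equation}
In the situation of Lemma \ref{L:boxes} (2), let $(\tilde h,\tilde m)$ be the data in $U_y$. By uniqueness in \eqref{e:decomposition}, there is a function $J$ on $4\varrho\B$ such that
\begin{equation}\label{e:transition}
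(g^{-1})_*\tilde m=Jm\qquad\text{and}\qquad h_\beta(\zeta)=J(\beta)\,\tilde h_{g(\beta)}(\xi(\zeta,\beta))
\end{equation}
for $m$-almost every $\beta\in4\varrho\B$ and all $\zeta\in4\varrho\D$. By \eqref{e:Harnack}, $J\approx1$.

\subsection{Integration by parts}

Let $f$ be a locally bounded Borel function on $M\setminus E$. We call $f$ {\it tame} if it is continuous on plaques and its Laplacians on plaques are measures of locally uniformly bounded mass. Then \eqref{e:decomposition} defines a measure $\ddc f\wedge T$. We call $f$ {\it regular} if it is $\mathcal C^2$ on plaques and $\nabla f$, $\Delta f$ are locally bounded. A regular function is tame, and $\ddc f\wedge T=(\Delta f)\sigma$.

\begin{lemma}\label{L:Stokes}
If $f$ is tame and vanishes near $E$, then $\int\ddc f\wedge T=0$.
\end{lemma}

\begin{proof}
Let $(h^i,m_i)$ be the data in $U_{x_i}$. Integration by parts on plaques gives
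$$\int\ddc f\wedge T=\sum_i\int\Big(\int_{\D\times\{\alpha\}}f\,\ddc(\rho_ih^i_\alpha)\Big)dm_i(\alpha).$$
By \eqref{e:Harnack}, the right-hand side is the integral of $f$ against a Radon measure on $X\setminus E$ which does not depend on $f$. Since $\ddc T=0$, this measure annihilates smooth test functions. So it is zero.
\end{proof}

\begin{lemma}\label{L:Caccioppoli}
Let $f$ be regular and bounded. Then
\begin{equation}\label{e:Caccioppoli}
\int\psi_L^2|\nabla f|^2d\sigma\lesssim\|f\|_\infty\int\psi_L^2|\Delta f|\,d\sigma+\frac{\|f\|_\infty^2}L.
\end{equation}
If moreover $\Delta f\in L^1(\sigma)$, then $\int\Delta f\,d\sigma=0$.
\end{lemma}

\begin{proof}
Lemma \ref{L:Stokes} applied to $\psi_L^2f^2$ gives
$$0=\int\big(2\psi_L^2|\nabla f|^2+2\psi_L^2f\Delta f+8\psi_Lf\,\nabla\psi_L\cdot\nabla f+f^2\Delta(\psi_L^2)\big)d\sigma.$$
The third term is at most $\psi_L^2|\nabla f|^2+16f^2|\nabla\psi_L|^2$ in absolute value. So \eqref{e:Caccioppoli} follows from \eqref{e:cutoff}.

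If $\Delta f\in L^1(\sigma)$, we deduce that $|\nabla f|\in L^2(\sigma)$. Lemma \ref{L:Stokes} also gives
$$0=\int(\psi_L\Delta f+2\nabla\psi_L\cdot\nabla f+f\Delta\psi_L)\,d\sigma.$$
By \eqref{e:cutoff}, the integrals of the last two terms tend to $0$ as $L\to\infty$.
\end{proof}

\subsection{Absence of closed currents}

\begin{lemma}\label{L:Sullivan}
There is a smooth real $1$-form $\theta$ on $X$ such that $d\theta\geq\omega$ on the leaves contained in $M$.
\end{lemma}

\begin{proof}
The directed positive currents of mass $1$ supported in $M$ form a weakly compact convex set, since no condition is imposed over $E$. By hypothesis, this set misses the closed subspace of closed currents. By the Hahn--Banach theorem, some smooth real $2$-form is at least $1$ on the first set and vanishes on the second. This form is exact by de Rham's theorem. It remains to test it on the Dirac currents tangent to $\Fc$ at the points of $M\setminus E$.
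\end{proof}

\section{Decay of the generalized Lelong functional}\label{S:Diagonal}

In this section we prove Theorem \ref{T:1}. Let $R$ be large. The constants do not depend on $R$.

\subsection{The density of the functional}

Consider the continuous kernel
$$K(\alpha):=\min\Big\{1,\Big(\frac{-\log\|\alpha\|}R-1\Big)^+\Big\},\qquad\alpha\in\C^{k-1}.$$
It equals $1$ for $\|\alpha\|\leq e^{-2R}$ and $0$ for $\|\alpha\|\geq e^{-R}$. In the box $U_x$ set
$$q_x(\zeta,\alpha):=\int_\B K(\alpha-\beta)\,h_\beta(\zeta)\,dm(\beta).$$
This function is harmonic on plaques, and $0\leq q_x\lesssim1$ on $U_x(1/2)$ by \eqref{e:Harnack}. Write $q_i:=q_{x_i}$ and
$$q:=\sum_i\rho_iq_i.$$

\begin{lemma}\label{L:q}
The function $q$ is regular, $0\leq q\lesssim1$, and for every $x$,
$$|q-q_x|+|\nabla(q-q_x)|+|\Delta q|\lesssim1/R\qquad\text{on } U_x(\varrho).$$
\end{lemma}

\begin{proof}
Let $U_y(\varrho)$ meet $U_x(\varrho)$, and consider a point $(\zeta,\alpha)$ of $U_x(3\varrho)$. For $R$ large, $\B(g(\alpha),e^{-R})$ is contained in $g(\B(\alpha,\varrho))$. So by \eqref{e:transition}, the value of $q_y$ at this point is
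$$\int_{\B(\alpha,\varrho)}K(g(\alpha)-g(\beta))\,J(\beta)\,\tilde h_{g(\beta)}(\xi(\zeta,\alpha))\,dm(\beta).$$
Where the integrand is nonzero, we have $\|\alpha-\beta\|\lesssim e^{-R}$, hence $|\xi(\zeta,\alpha)-\xi(\zeta,\beta)|\lesssim e^{-R}$. By \eqref{e:Harnack} and \eqref{e:transition}, we get there
$$J(\beta)\,\tilde h_{g(\beta)}(\xi(\zeta,\alpha))=h_\beta(\zeta)+O(e^{-R}).$$
Since $g$ is bi-Lipschitz, we also have
$$|K(g(\alpha)-g(\beta))-K(\alpha-\beta)|\lesssim1/R.$$
Therefore $|q_y-q_x|\lesssim1/R$ on $U_x(3\varrho)$. This difference is harmonic on plaques, so its leafwise gradient is $O(1/R)$ on $U_x(\varrho)$. The lemma now follows from the identity $q-q_x=\sum_i\rho_i(q_i-q_x)$ and Lemma \ref{L:boxes} (3).
\end{proof}

Set $L:=\sqrt R$. Lemma \ref{L:q}, \eqref{e:cutoff} and \eqref{e:Caccioppoli} give
\begin{equation}\label{e:energy}
\int\psi_L^2|\nabla q|^2d\sigma\lesssim\frac LR+\frac1L\lesssim R^{-1/2}.
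\end{equation}

\subsection{The current $qT$ is almost closed}

The next step uses the symmetry of $T\otimes T$ to move the derivative from $T$ to $q$.

\begin{proposition}\label{P:almost-closed}
We have $\int\psi_L\,q\,T\wedge\omega\lesssim R^{-1/4}$.
\end{proposition}

\begin{proof}
Let $\theta$ be given by Lemma \ref{L:Sullivan}, and set $\theta_i:=\rho_i\psi_L\theta$. The $\hat\omega$-norm of $\theta$ is $O(e^{-s})$. By Lemma \ref{L:boxes} and Cauchy's estimates for $\Phi_{x_i}$, the form $\Phi_{x_i}^*\theta_i$ has $\mathcal C^1$-norm $O(e^{-s(x_i)})$. Note that
$$\sum_ie^{-s(x_i)}\lesssim1\qquad\text{and}\qquad\int e^{-s}d\sigma\lesssim1.$$
Since $\psi_L\,d\theta=\sum_id\theta_i-d\psi_L\wedge\theta$, Lemmas \ref{L:Sullivan} and \ref{L:q} yield
\begin{equation}\label{e:sum}
\int\psi_L\,q\,T\wedge\omega\leq\int\psi_L\,q\,d\theta\wedge T=\sum_i\int q_i\,d\theta_i\wedge T+O(R^{-1}+e^{-L}).
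\end{equation}

Fix $i$ and work in $U_{x_i}$. Let $\theta_{i,\alpha}$ be the restriction of $\theta_i$ to $\D\times\{\alpha\}$, viewed as a form with compact support in $\varrho\D$. By Stokes' formula,
$$\int q_i\,d\theta_i\wedge T=-\iint K(\alpha-\beta)\Big(\int_\D(h_\alpha\,dh_\beta+h_\beta\,dh_\alpha)\wedge\theta_{i,\alpha}\Big)dm(\alpha)\,dm(\beta).$$
Exchange $\alpha$ and $\beta$ in the second term. The right-hand side becomes
$$-\iint K(\alpha-\beta)\Big(\int_\D h_\alpha\,dh_\beta\wedge(\theta_{i,\alpha}+\theta_{i,\beta})\Big)dm(\alpha)\,dm(\beta).$$
Where $K(\alpha-\beta)\neq0$, we have $|\theta_{i,\beta}-\theta_{i,\alpha}|\lesssim e^{-R-s(x_i)}$. Using \eqref{e:Harnack}, we obtain
$$\int q_i\,d\theta_i\wedge T=-2\int dq_i\wedge\theta_i\wedge T+O(e^{-R-s(x_i)}).$$

Now sum over $i$, and replace $\nabla q_i$ by $\nabla q$ using Lemma \ref{L:q}. The right-hand side of \eqref{e:sum} is at most a constant times
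$$\int\psi_L|\nabla q|\,e^{-s}d\sigma+R^{-1}.$$
Since $\int e^{-2s}d\sigma=1$, the Cauchy--Schwarz inequality and \eqref{e:energy} conclude the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:1}]
Fix $x\in X\setminus E$. For $R$ large, $\psi_L=1$ on $U_x$. Proposition \ref{P:almost-closed} and Lemma \ref{L:q} show that $\int_{U_x(\varrho)}q_x\,T\wedge\omega\lesssim R^{-1/4}$. By \eqref{e:Harnack}, this implies
$$(m\otimes m)\{\|\alpha\|<\varrho,\ \|\alpha-\beta\|<e^{-2R}\}\leq c(x)R^{-1/4}.$$
With $r=e^{-2R}$, this is the desired estimate in $U_x(\varrho)$.

Now consider an arbitrary flow box. Each point of $\{0\}\times\Sigma'$ has a small product neighborhood contained in some $U_x(\varrho)$. There the two transverse coordinates differ by a bi-Lipschitz map, and the two transverse measures are comparable, as in \eqref{e:transition}. A finite cover gives the first assertion.

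The bound on $\nu_1$ follows from \eqref{e:functional}. The last bound holds because two points of $\B(\alpha,r)$ are at distance less than $2r$.
\end{proof}

\section{Logarithmic mass near the singularities}\label{S:Barrier}

From now on all singularities are non-nodal. The aim of this section is the following estimate.

\begin{proposition}\label{P:log-mass}
With $\delta$ as in \eqref{e:delta}, we have $\int s^{\delta-1}d\sigma\lesssim1$.
\end{proposition}

It suffices to work near one point $a\in E$. A change of coordinates alters $s$ by a bounded function, so we are free to choose them.

\subsection{Analysis in local coordinates}

Denote by $|z|_{(1)}\geq|z|_{(2)}$ the two largest among the numbers $|z_1|,\ldots,|z_k|$. Let $A:=\{|z|_{(2)}=0\}$ be the union of the axes. Then $\dist(z,A)\approx|z|_{(2)}$. The next lemma replaces linearization.

\begin{lemma}\label{L:axes}
There are coordinates centered at $a$ in which the axes are invariant and $v=\sum v_j\,\partial/\partial z_j$ satisfies
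$$v_j(z)/z_j=\lambda_j+O(\|z\|)\qquad\text{whenever } |z_j|\geq|z|_{(2)}>0.$$
\end{lemma}

\begin{proof}
The eigenvalues are distinct, so we may assume that the linear part is diagonal. Fix $j$. We look for an invariant curve of the form $z_j=t$, $z_i=ty_i(t)$ for $i\neq j$, with $y(0)=0$. The equation is
$$ty_i'=(\lambda_i/\lambda_j-1)y_i+tF_i(t,y),$$
with $F_i$ holomorphic. No number $\lambda_i/\lambda_j-1$ is a positive integer. Under this condition the Briot--Bouquet theorem provides a holomorphic solution, see \cite[Chapter 4]{IKSY}.

We thus obtain invariant curves $\Gamma_j(t)=te_j+O(t^2)$. Use $z\mapsto\sum_j\Gamma_j(z_j)$ as a new chart. The axes become invariant and the linear part is unchanged. Since $v_j$ vanishes on the $i$-th axis for $i\neq j$, every monomial of $v_j-\lambda_jz_j$ is divisible by $z_j^2$ or by a product of two distinct coordinates. Hence
$$|v_j-\lambda_jz_j|\lesssim|z_j|^2+|z|_{(1)}|z|_{(2)},$$
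and the lemma follows.
\end{proof}

\subsection{A leafwise superharmonic barrier}

Set $b_1:=8/9+\delta$ and $b_2:=1/9$. Then $0<b_2<b_1<1$ and $b_1+b_2=1+\delta$. Since $b_1b_2>8/81>1/12$,
$$(1-b_1)(1-b_2)-b_1b_2\varkappa^2=b_1b_2(1-\varkappa^2)-\delta>0.$$
So we can fix $\varkappa'>\varkappa$ such that
\begin{equation}\label{e:definite}
b_1b_2\varkappa'^2<(1-b_1)(1-b_2).
\end{equation}
Near $a$ define the following functions with values in $(1,\infty]$:
$$u_j:=-\log|z_j|,\qquad G_{ij}:=u_i^{b_1}u_j^{b_2},\qquad G:=\min_{i\neq j}G_{ij}.$$
The function $G$ is continuous, and it is infinite exactly on $A$. Since $b_1>b_2$, at a point outside $A$ the minimum is attained only for pairs with $|z_i|=|z|_{(1)}$ and $|z_j|=|z|_{(2)}$. We call these pairs {\it active}. Note that $G\geq s^{1+\delta}$.

\begin{lemma}\label{L:barrier}
There are $c>0$ and a ball $U$ around $a$ such that the following holds in $U\setminus\{a\}$. For every $n$, the function $G_n:=\min(G,n)$ is tame and locally Lipschitz. On every plaque, $|\nabla G_n|\lesssim G$ almost everywhere, uniformly in $n$, and
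$$\ddc G_n\leq-c\,s^{\delta-1}\mathbf 1_{\{G<n\}}\,\hat\omega.$$
\end{lemma}

\begin{proof}
Let $(i,j)$ be active at a point $z\notin A$. Parametrize the leaf by the time $\zeta$ of $v$. Near $z$ the functions $u_i$ and $u_j$ are harmonic in $\zeta$. Put
$$P:=\frac{\partial_\zeta u_i}{u_i}=-\frac{v_i}{2z_iu_i},\qquad Q:=\frac{\partial_\zeta u_j}{u_j}=-\frac{v_j}{2z_ju_j}.$$
Then $\partial_\zeta G_{ij}=G_{ij}(b_1P+b_2Q)$, and
$$\partial_\zeta\partial_{\bar\zeta}G_{ij}=-G_{ij}\big(b_1(1-b_1)|P|^2+b_2(1-b_2)|Q|^2-2b_1b_2\operatorname{Re}(P\overline Q)\big).$$
If $U$ is small, Lemma \ref{L:axes} shows that at $z$,
$$|P|\approx1/s,\qquad|Q|\lesssim1,\qquad\operatorname{Re}(P\overline Q)\leq\varkappa'|P||Q|.$$
By \eqref{e:definite}, the quadratic expression in parentheses is at least a positive constant times $|P|^2$. So at $z$ we have $|\nabla G_{ij}|\lesssim G$ and
$$\Delta G_{ij}\leq-2c\,Gs^{-2}\leq-2c\,s^{\delta-1}$$
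for a uniform $c>0$. By continuity, $\Delta G_{ij}\leq-c\,s^{\delta-1}$ near $z$.

Near $z$, the function $G$ is the minimum of the $G_{ij}$ which are active at $z$. On a small piece of plaque, add to all of them a solution $w$ of $\Delta w=c\,s^{\delta-1}$. A minimum of superharmonic functions is superharmonic, so $\ddc G\leq-c\,s^{\delta-1}\hat\omega$ on plaques outside $A$.

Finally, $G_n=n$ near $A$. Thus $G_n$ is superharmonic on all plaques, and it coincides with $G$ on the open set $\{G<n\}$. This gives the stated inequality. Locally $G_n$ is a minimum of finitely many smooth functions. So it is locally Lipschitz and semiconcave, hence tame.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:log-mass}]
Let $\vartheta\geq0$ be smooth, compactly supported in $U$, and equal to $1$ near $a$. Set $Y:=\supp d\vartheta$. The function $\vartheta(G_n-n)$ is tame and vanishes near $E$, and $\langle T,\ddc\vartheta\rangle=0$. So Lemma \ref{L:Stokes} gives $\int\ddc(\vartheta G_n)\wedge T=0$. Expanding and using Lemma \ref{L:barrier}, we obtain
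\begin{equation}\label{e:barrier}
c\int_{\{G<n\}}\vartheta\,s^{\delta-1}d\sigma\leq\int(2\nabla\vartheta\cdot\nabla G_n+G_n\Delta\vartheta)\,d\sigma\lesssim\int_YG\,d\sigma.
\end{equation}
On $Y$ we have $G\lesssim1+|\log\dist(\cdot,A)|^{1/9}$. The set $A\cap Y$ is covered by finitely many flow boxes in which $A$ is a plaque. By Theorem \ref{T:1},
$$\sigma\big(Y\cap\{\dist(\cdot,A)<e^{-t}\}\big)\lesssim t^{-1/8}\qquad\text{for } t\geq1.$$
Since $1/9<1/8$, the right-hand side of \eqref{e:barrier} is bounded. Theorem \ref{T:1} also shows that transverse measures have no atoms, so $\sigma(A\setminus\{a\})=0$. It remains to let $n\to\infty$.
\end{proof}

\section{Integrability of the holonomy cocycle}\label{S:Holonomy}

\subsection{The Poincar\'e metric}

For Brody hyperbolic foliations the next estimate is known, see \cite{DNS14} for linearizable singularities and \cite{Ba} for non-degenerate ones. We include a proof under our hypotheses.

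\begin{lemma}\label{L:Poincare}
The leaves in $M$ are hyperbolic, and on them $g_P\approx s^{-2}\hat\omega$. In particular, $\mu\approx s^{-2}\sigma$ is finite.
\end{lemma}

\begin{proof}
We claim that $\|\phi'(0)\|_\omega$ is bounded over all holomorphic maps $\phi$ from $\D$ to a leaf in $M$. Otherwise, Brody's lemma gives a non-constant map $\phi:\C\to X$ with $\phi^*\omega\leq\phi^*d\theta$. By Stokes' formula, the area of $\phi|_{r\D}$ is then bounded by a constant times the length of its boundary, for all $r$. This contradicts Ahlfors' lemma. So the leaves are hyperbolic and $\omega\lesssim g_P$. The Schwarz lemma on plaques gives $g_P\lesssim\hat\omega$. This proves the estimate away from $E$.

Let $x$ be close to $a\in E$. By Gronwall's lemma, the flow of $v$ from $x$ is defined for $|\zeta|<c\,s(x)$. The Schwarz lemma gives $g_P\lesssim s^{-2}\hat\omega$ at $x$.

For the converse, observe that on the leaves near $a$ we have $\partial_\zeta\partial_{\bar\zeta}s\leq0$ and
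$$-2\,\partial_\zeta\partial_{\bar\zeta}s+4|\partial_\zeta s|^2=\|v\|^2/\|z\|^2\approx1.$$
Therefore $\partial_\zeta\partial_{\bar\zeta}(-\log s)\gtrsim s^{-2}$. In other words, the curvature of $s^{-2}|d\zeta|^2$ is bounded above by a negative constant. By the claim, a universal covering $\phi_x$ of the leaf with $\phi_x(0)=x$ maps a disc of fixed radius into $\{s>2\}$. The Ahlfors--Schwarz lemma on this disc gives $s^{-2}\hat\omega\lesssim g_P$ at $x$.

The finiteness of $\mu$ follows from \eqref{e:Skoda}.
\end{proof}

\subsection{End of the proof of Theorem \ref{T:2}}

For $t\geq2$ we have $\nu(T,a,e^{-t})\lesssim\int_{\{s>t\}}e^{-2(s-t)}d\sigma$. By Fubini's theorem and Proposition \ref{P:log-mass},
$$\int_2^\infty t^{\delta-1}\nu(T,a,e^{-t})\,dt\lesssim\int s^{\delta-1}d\sigma\lesssim1.$$
Since $\nu(T,a,e^{-t})$ is decreasing in $t$, assertion (1) follows.

Lemma \ref{L:Poincare} and Proposition \ref{P:log-mass} give
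\begin{equation}\label{e:moment}
\int s^{1+\delta}d\mu\lesssim1,
\end{equation}
which is assertion (2).

Let $\gamma$ be a leafwise path starting at $x$. Let $d_t$ and $\ell_t$ be the Poincar\'e length and the $\hat\omega$-length of the Poincar\'e geodesic homotopic to $\gamma|_{[0,t]}$ with fixed endpoints. By Lemma \ref{L:Poincare}, $|d\log s|_P$ is bounded. So $s\leq s(x)e^{Cd_t}$ along this geodesic. After increasing $C$, we get
\begin{equation}\label{e:length}
1+\ell_t\lesssim s(x)e^{Cd_t}.
\end{equation}
The holonomy depends only on the homotopy class. The geodesic is covered by a chain of $O(1+\ell_t)$ boxes from Lemma \ref{L:boxes}, and $s$ varies along it by $O(\ell_t)$. Hence
\begin{equation}\label{e:holonomy}
\log^+\|\Hc(\gamma,t)^{\pm1}\|\lesssim1+\ell_t.
\end{equation}
Under $W_x$, the variable $d_t$ is the distance from the origin of a Brownian motion in the hyperbolic disc. For fixed $n$, the variable $\sup_{t\leq n}d_t$ has Gaussian tails, so all its exponential moments are finite. By \eqref{e:moment} and \eqref{e:length},
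\begin{equation}\label{e:length-integrable}
\sup_{t\leq n}\ell_t\in L^{1+\delta}(\bar\mu).
\end{equation}
Together with \eqref{e:holonomy}, this proves assertion (3). \qed

\section{The Lyapunov exponents}\label{S:Lyapunov}

In this section we prove Theorem \ref{T:3}. So $T$ is extremal and $\mu$ is a probability measure. Let $D_tf(x):=\int f(\gamma(t))\,dW_x(\gamma)$ be the leafwise heat semigroup. We refer to \cite{DNS12,Ng17} for its construction and for questions of measurability.

We will use Dynkin's formula in the following form. Let $F$ be a smooth function on the hyperbolic disc, with at most exponential growth and bounded Laplacian. Then, for a Brownian path $\gamma$, the variables $F(\gamma(t))-F(\gamma(0))$ and $\int_0^t\Delta_PF(\gamma(\tau))\,d\tau$ have the same expectation.

\subsection{Existence of the exponents}

\begin{proof}[Proof of assertion (1) of Theorem \ref{T:3}]
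Let $f$ be a smooth test function on $X\setminus E$. The function $D_tf$ is regular and bounded, and $\Delta_PD_tf=D_t\Delta_Pf$ is bounded. Since $\mu$ is finite, Lemma \ref{L:Caccioppoli} gives
$$\frac d{dt}\int D_tf\,d\mu=\int\Delta_PD_tf\,d\mu=0.$$
So $\mu$ is stationary, and $\bar\mu$ is invariant under the time shifts.

Let $Z\subset M\setminus E$ be a Borel union of leaves, and let $f$ be smooth on $X$. Lemma \ref{L:Caccioppoli} applied to $\mathbf 1_Zf$ gives $\langle\mathbf 1_ZT,\ddc f\rangle=0$. So $\mathbf 1_ZT$ is harmonic. By extremality, $\mu(Z)$ is $0$ or $1$.

If a Borel set $Z'$ satisfies $D_1\mathbf 1_{Z'}=\mathbf 1_{Z'}$ almost everywhere, it agrees almost everywhere with $\{D_1\mathbf 1_{Z'}=1\}$. The latter set is a union of leaves, because the heat kernel is positive. Hence $\mu$ is ergodic for $D_1$, and $\bar\mu$ is ergodic for the shift by time $1$.

By Theorem \ref{T:2} (3), Oseledec's theorem \cite{Ru} applies to $\Hc(\gamma,n)$, and the exponents are finite and constant. The supremum over $t\leq1$ in that assertion allows us to pass from integer to real times.
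\end{proof}

\subsection{The cohomological formula}

\begin{proof}[Proof of assertion (2) of Theorem \ref{T:3}]
Fix smooth Hermitian metrics $|\cdot|_0$ on $T_\Fc$ and on $\Nc$. The function $f:=\log(s|v|_P/|v|_0)$ does not depend on the local generator $v$. It is bounded by Lemma \ref{L:Poincare}. On the leaves,
$$\ddc f=\ddc\log s+\frac1{2\pi}g_P-c_1(K_\Fc).$$
So $\Delta f$ is locally bounded, and $f$ is regular by the interior gradient estimate. By \eqref{e:Skoda}, each term on the right has finite mass against $T$. Lemma \ref{L:Caccioppoli} gives $\int\ddc f\wedge T=0$.

Next, apply Lemma \ref{L:Stokes} to $\psi_L\log s$. By \eqref{e:Skoda} and \eqref{e:cutoff}, the terms containing derivatives of $\psi_L$ are $O(L^{-1}\log 2L)$. So $\int\ddc\log s\wedge T=0$. We conclude that $2\pi\langle T,c_1(K_\Fc)\rangle=1$.

On the universal cover of a leaf, let $e$ be a nonzero section of $\det N$ which is invariant under holonomy. It is holomorphic, so
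$$(\Delta_P\log|e|_0)\,g_P=-2\pi\,c_1(\Nc).$$
This Laplacian is bounded, since $\omega\lesssim g_P$. Let $|e|$ be the norm induced by $\omega$. Then $\log(|e|/|e|_0)$ is a function on $X\setminus E$ of size $O(s)$. By \eqref{e:moment} it is $\mu$-integrable, so its increment between times $0$ and $1$ has mean zero. By \eqref{e:length} and \eqref{e:holonomy}, $\log|e|_0$ has at most exponential growth. Dynkin's formula and the stationarity of $\mu$ now give
$$\sum_j\chi_j=\int\log|\det\Hc(\gamma,1)|\,d\bar\mu=\int\Delta_P\log|e|_0\,d\mu=-2\pi\langle T,c_1(\Nc)\rangle.\qedhere$$
\end{proof}

\subsection{Entropy, dimension and the smallest exponent}

The argument below is modeled on Ledrappier's inequality between entropy, dimension and exponents \cite{Le}. For foliated surfaces, relations of this kind are studied by Deroin--Dupont--Kleptsyn \cite{DDK}. Theorem \ref{T:2} supplies the domination which is needed near $E$.

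\begin{proof}[Proof of assertion (3) of Theorem \ref{T:3}]
If $H(T)=0$, then almost all $h_\alpha$ are constant, and $T$ is closed on $X\setminus E$. For every smooth $1$-form $\phi$ on $X$ we have $\langle T,d\psi_L\wedge\phi\rangle=O(e^{-L})$. So $T$ is closed on $X$, which is excluded. Thus $H(T)>0$.

For $x\in M\setminus E$, let $i(x)$ be the first index with $x\in V_{i(x)}$, and let $\alpha(x)$ be the transverse coordinate of $x$ in that box. Set
$$I(x,t):=-\log m_{i(x)}\big(\B(\alpha(x),\varrho e^{-t})\big)\qquad\text{for } t\geq0.$$
This function is increasing in $t$ and uniformly bounded below. Suppose that $x$ and $y$ are joined by a leafwise path of sufficiently small $\hat\omega$-length. Then Lemma \ref{L:boxes} (2) and \eqref{e:transition} give
\begin{equation}\label{e:one-step}
I(x,t)\leq I(y,t+C)+C\qquad\text{for all } t\geq0.
\end{equation}
So $\limsup_{t\to\infty}I(x,t)/t$ is constant on leaves. It is therefore almost everywhere equal to a constant $\bar d\leq2k-2$.

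Fix $n\geq1$, and write $x=\gamma(0)$, $y=\gamma(n)$. For $S\geq1$ consider the bounded function
$$f_S(x):=\frac1S\int_0^S\min\{I(x,t),2kS\}\,dt.$$
By stationarity, $f_S(x)-f_S(y)$ has $\bar\mu$-mean zero. Iterating \eqref{e:one-step} along the geodesic gives $I(x,t)\leq I(y,t+\ell)+\ell$, with $\ell\lesssim1+\ell_n$. Consequently,
\begin{equation}\label{e:domination}
f_S(x)-f_S(y)\leq\ell+\frac{\ell\,(2kS+C)}S\lesssim1+\ell_n.
\end{equation}
The right-hand side does not depend on $S$, and it is integrable by \eqref{e:length-integrable}.

We next bound the upper limit of $f_S(x)-f_S(y)$ as $S\to\infty$. In the transverse coordinates, the holonomy along $\gamma|_{[0,n]}$ is a composition $g_\gamma$ of transition maps between the boxes $U_{x_i}$. There are countably many such compositions. By \eqref{e:transition}, each of them has a density $J_\gamma$ such that $(g_\gamma^{-1})_*m_{i(y)}=J_\gamma m_{i(x)}$ on its domain.

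Transition maps preserve null sets. So, after removing a $\mu$-null union of leaves, we may assume that \eqref{e:transition} holds on all remaining plaques. By the Lebesgue--Besicovitch theorem, we may also assume that $\alpha(x)$ is a Lebesgue point of all the densities defined near it. Put
$$\Lambda:=1+\log^+\|Dg_\gamma(\alpha(x))^{-1}\|.$$
For small $r$, the set $g_\gamma(\B(\alpha(x),r))$ contains $\B(\alpha(y),re^{-\Lambda})$. Hence
$$I(x,t)\leq I(y,t+\Lambda)+\log J_\gamma(\alpha(x))+o(1)\qquad\text{as } t\to\infty.$$
Since $\bar d<2k$, almost surely the truncation in $f_S(x)$ and $f_S(y)$ has no effect for large $S$. Averaging over $t\in[0,S]$, we obtain
$$\limsup_{S\to\infty}\big(f_S(x)-f_S(y)\big)\leq\bar d\,\Lambda+\log J_\gamma(\alpha(x)).$$
By \eqref{e:domination} and Fatou's lemma,
\begin{equation}\label{e:Fatou}
0\leq\bar d\int\Lambda\,d\bar\mu+\int\log J_\gamma(\alpha(x))\,d\bar\mu.
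\end{equation}

It remains to estimate the two integrals. By \eqref{e:transition}, the function $h_{\alpha(x)}$ continues to a positive harmonic function $h$ on the universal cover of the leaf. By \eqref{e:Harnack},
$$\log J_\gamma(\alpha(x))=\log h(\gamma(n))-\log h(\gamma(0))+O(1),$$
where $\gamma$ is lifted to the cover and the error is uniform in $n$. Moreover, $\Delta_P\log h=-|d\log h|_P^2$, and $|d\log h|_P\leq1$ by Harnack's inequality. Dynkin's formula shows that the second integral in \eqref{e:Fatou} equals $-nH(T)+O(1)$.

By Lemma \ref{L:boxes} (1),
$$\Lambda\leq\log^+\|\Hc(\gamma,n)^{-1}\|+s(x)+s(y)+C.$$
By Kingman's theorem, $n^{-1}\log\|\Hc(\gamma,n)^{-1}\|$ converges to $-\chi_{k-1}$ in $L^1(\bar\mu)$. Divide \eqref{e:Fatou} by $n$, use \eqref{e:moment}, and let $n\to\infty$. We get
$$H(T)\leq\bar d\,\max(0,-\chi_{k-1}).$$
Since $H(T)>0$, the assertion follows.
\end{proof}

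\end{document}
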